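\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\bbq{\mathbb{Q}}
\def\bbr{\mathbb{R}}
\def\bba{\mathbb{A}}
\def\ocal{\mathcal{O}}
\def\lcal{\mathcal{L}}
\def\ncal{\mathcal{N}}
\def\ccal{\mathcal{C}}
\def\gcal{\mathcal{G}}
\def\pf{\mathfrak{p}}
\def\Pf{\mathfrak{P}}
\def\qf{\mathfrak{q}}
\def\cf{\mathfrak{c}}
\def\df{\mathfrak{d}}
\def\ef{\mathfrak{e}}
\def\ff{\mathfrak{f}}
\def\mf{\mathfrak{m}}
\def\tf{\mathfrak{t}}
\def\wf{\mathfrak{w}}
\def\yf{\mathfrak{y}}
\def\Nm{\mathrm{N}}
\def\an{\mathrm{an}}
\def\vare{\varepsilon}

\title{The growth of the Markov spectrum in all dimensions and over all number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
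Over any number field and in any number $n\geq3$ of variables, the number of classes of indefinite quadratic forms with Markov invariant at least $1/X$ is shown to be asymptotic to $\gamma X\log X$, where $\gamma$ is an explicit adelic integral. The number of distinct invariants is asymptotic to $\gamma'X(\log X)^{\delta-1}$, where $\delta$ is the density of the primes which are norms of ideals of the field.
\end{abstract}

\maketitle

\section{Introduction}\label{sec;intro}

Let $K$ be a number field with ring of integers $\ocal$. Let $K_\infty=K\otimes\bbr$ and let $\Nm$ be the absolute value of the norm from $K_\infty$ to $\bbr$. Fix $n\geq3$. We consider nondegenerate quadratic forms $Q(x)=x^tSx$ on $K_\infty^n$ which are indefinite at every real place, and put
\[
m(Q)=\inf\{\Nm Q(x):\ x\in\ocal^n,\ \Nm Q(x)\neq0\},\qquad \mu(Q)=\frac{m(Q)^n}{\Nm\det S}.
\]
The Markov invariant $\mu(Q)$ depends only on the \emph{class} of $Q$, that is, on its orbit under $\mathrm{GL}_n(\ocal)$ and multiplication by $K_\infty^\times$. Let $M_n$ be the set of positive values of $\mu$, and let $\ncal_n(X)$ be the number of classes with $\mu(Q)\geq1/X$. We write $M_n^\an$ and $\ncal_n^\an(X)$ when only \emph{anisotropic} forms are admitted, that is, forms with $\Nm Q(x)\ne0$ for all $0\neq x\in\ocal^n$. For $K=\bbq$ the set $M_n^\an\cup\{0\}$ is the classical Markov spectrum.

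G.~A.~Margulis~\cite{Mar1} for $K=\bbq$, and A.~Borel and G.~Prasad~\cite{BP} in general, proved that $\mu(Q)=0$ unless $Q$ is proportional to a form defined over $K$. Thus the spectrum comes from closed orbits of orthogonal groups, and $M_n^\an$ is empty for $n\geq5$. For $K=\bbq$ and $n=3,4$ the finiteness of $\ncal_n^\an(X)$ follows from \cite{Mar1} and the work of Cassels and Swinnerton-Dyer~\cite{CS}. In~\cite{Mar2} Margulis asked for a bound.

A.~Mohammadi~\cite{Mo} gave a polynomial bound for rational ternary forms, with exponent $784\times10^5$. He obtained it by making explicit a case of the equidistribution theorem of Einsiedler, Margulis and Venkatesh~\cite{EMV}. Recently A.~Gamburd, A.~Ghosh, P.~Sarnak and J.~P.~Whang~\cite{GGSW} proved $\ncal_3^\an(X)\sim\gamma X\log X$ for $K=\bbq$. Here we answer Margulis' question for every $K$ and every $n$.

Let $r_1$ be the number of real places of $K$, let $h$ be its class number, and let $\rho$ be the residue of $\zeta_K$ at $1$.

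\begin{thm}\label{thm;classes}
For every number field $K$ and every $n\geq3$ we have $\ncal_n(X)\sim\gamma_nX\log X$ as $X\to\infty$, where
\begin{equation}\label{e;gamma}
0<\gamma_n=\frac{(n-1)^{r_1}\rho^2}{2^{r_1+1}h}\int_\Omega m^*(\Lambda)^n\,d\lambda(\Lambda)<\infty .
\end{equation}
Here $\Omega$ is a space of collections $\Lambda=(\Lambda_\pf)$ of local lattices, $\lambda$ is an explicit product measure, and $m^*(\Lambda)$ is the least norm of a nonzero integer represented by all the $\Lambda_\pf$; see Section~\ref{sec;proof}. For $n=3,4$ the same holds for $\ncal_n^\an(X)$, with the integral restricted to those $\Lambda$ which have an anisotropic component.
\end{thm}

The final estimate of \cite{Mo} concerns the points of the spectrum, counted without multiplicity. Their growth depends on the field. Let $\delta_K>0$ be the density of the rational primes which are norms of ideals of $\ocal$. For example, $\delta_K=1/[K:\bbq]$ when $K/\bbq$ is Galois.

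\begin{thm}\label{thm;points}
For every number field $K$ and every $n\geq3$ there is $\gamma_n'>0$ such that
\[
\#\bigl(M_n\cap[1/X,\infty)\bigr)\sim\gamma'_n\,X(\log X)^{\delta_K-1}\qquad\text{as }X\to\infty .
\]
For $n=3,4$ the same holds for $M_n^\an$, again with a positive constant.
\end{thm}

In particular the true value of the exponent in that estimate is $1$.

From \cite{GGSW} we take the general plan. One separates the squarefree part of the determinant from its highly ramified part, observes that almost every genus is a single class, and justifies a passage to the limit. The difficulty lies in the last step, because a form with a large minimum is counted even when its determinant is much larger than $X$. In \cite{GGSW} such forms are controlled by Burgess' bound, a lower bound sieve and a combinatorial bootstrap.

We replace these by one large deviation estimate, Corollary~\ref{cor;tail}. Among forms of bounded determinant, the proportion with minimum greater than $R$ is $O(R^{-2(n-1)+\vare})$, uniformly in the bound on the determinant. This suffices because $2(n-1)>n$. Its proof combines Watson's use of character sums to produce small values~\cite{Wa} with Linnik's large sieve argument for the least non-residue~\cite{Li}. The character sums are estimated by Poisson summation alone, which is why $K$ may be arbitrary.

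Dynamics enters only through \cite{BP}. We obtain no error term in either theorem. We also do not improve the rate of equidistribution of an individual closed orbit, and our method says nothing about the companion conjecture of \cite{CS} on products of three linear forms.

\section{Notation and preliminaries}\label{sec;notation}

Put $g=[K:\bbq]$ and $U=\ocal^\times$. The letter $\pf$ denotes a nonzero prime ideal, $v_\pf$ its valuation, and $q_\pf=\Nm\pf$. For an ideal or a positive integer, $\omega$ and $\tau$ denote the numbers of prime divisors and of all divisors. The letter $C$ stands for constants depending only on $K$ and $n$. Implied constants may depend on $K$, $n$ and on fixed auxiliary parameters. Our reference for quadratic forms is \cite{OM}.

A \emph{lattice} over $\ocal$ or $\ocal_\pf$ is a projective module of rank $n$ with a nondegenerate symmetric bilinear form $B$, valued in the field of fractions. We put $Q(x)=B(x,x)$. The \emph{scale} of the lattice is the ideal generated by the values of $B$. Fix a set $\ccal$ of integral ideals, one in each ideal class. Let $\Sigma_0$ be the set of primes dividing $2\prod_{\cf\in\ccal}\cf$, and put $\qf=8\prod_{\cf\in\ccal}\cf\prod_{\pf\in\Sigma_0}\pf$.

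Let $\lcal$ be the set of isometry classes of free $\ocal$-lattices which are indefinite at every real place and whose scale lies in $\ccal$. For $L\in\lcal$ the determinant $\det L\in\ocal$ is defined modulo $U^2$. Put $D(L)=\Nm\det L$, and let $m(L)$ be the least norm of a nonzero value of $Q$ on $L$. Both are positive integers. The finite group $U/U^2$ acts on $\lcal$ by multiplying the form.

The theorem of Borel and Prasad \cite[Theorem A]{BP} says the following. If a form as in Section~\ref{sec;intro} is not in $K_\infty^\times$ times a form over $K$, then for every $\vare>0$ there is $x\in\ocal^n$ with $0<|Q(x)|_v<\vare$ at all archimedean places $v$. On the other hand, a form over $K$ has a multiple with scale in $\ccal$, and this multiple is unique up to $U$. Hence
\begin{equation}\label{e;reduction}
\begin{gathered}
\text{the classes with $\mu>0$ are the $U/U^2$-orbits in $\lcal$,}\\
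\text{and }\ \mu(L)=m(L)^n/D(L).
\end{gathered}
\end{equation}

Let $\Lambda$ be an $\ocal_\pf$-lattice of scale $\cf\ocal_\pf$, where $\cf\in\ccal$. If $\pf\notin\Sigma_0$, we call $\pf$ \emph{good} when $v_\pf(\det\Lambda)=0$ and \emph{tame} when $v_\pf(\det\Lambda)=1$. In all other cases, including all $\pf\in\Sigma_0$, we call $\pf$ \emph{wild}. For $L\in\lcal$ we write $(\det L)=\wf\tf$, where $\tf$ is the product of the tame primes and $\wf=\wf(L)$ is supported on the wild ones. Let $\theta(\Lambda)\supset K_\pf^{\times2}$ be the group of spinor norms of $\mathrm{SO}(\Lambda)$.

\begin{lem}\label{lem;local}
Let $\Lambda$ be as above.
\begin{itemize}
\item[(i)] If $\pf$ is good, then $\Lambda$ is determined by its determinant, it represents every element of $\ocal_\pf$, and $\theta(\Lambda)\supset\ocal_\pf^\times$.
\item[(ii)] If $\pf$ is tame, then exactly two lattices have the determinant of $\Lambda$, and their Hasse invariants differ. Moreover $\theta(\Lambda)=K_\pf^\times$, and multiplying the form by a nonsquare unit changes the isometry class. If $n=3$, exactly one of the two lattices is anisotropic.
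\item[(iii)] Let $\pf\notin\Sigma_0$. If the form has rank at least two modulo $\pf$, then $\Lambda$ represents every unit. If it has rank one, then $\Lambda$ represents exactly one square class of units, and $v_\pf(\det\Lambda)\geq n-1$.
\item[(iv)] If $\pf\in\Sigma_0$, there is $a_\pf$ with $v_\pf(a_\pf)\leq v_\pf(2\cf)$ such that $\Lambda$ represents every $a\equiv a_\pf \pmod{\qf\ocal_\pf}$.
\item[(v)] There are at most $C(k+1)^n$ classes $\Lambda$ with $v_\pf(\det\Lambda)=k$.
\end{itemize}
\end{lem}

\begin{proof}
For odd $\pf$ a lattice is determined by the scales, ranks and determinants of its Jordan components. A component of rank at least two gives every unit as a spinor norm, see \cite[\S92]{OM}. In case (i) the lattice contains a hyperbolic plane. In case (ii) it is $\Lambda_0\perp\langle\pi u\rangle$, with $\Lambda_0$ unimodular, $\pi$ a uniformizer and $u$ a unit. Its invariants are the square classes of $\det\Lambda_0$ and $u$, and its Hasse invariant is the Hilbert symbol $(\det\Lambda_0,\pi)$. The product of the reflections in a vector of unit length and in the last basis vector has spinor norm of odd valuation. This gives (i) and (ii), and (iii) is Hensel's lemma.

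For (iv), the identity $2B(x,y)=Q(x+y)-Q(x)-Q(y)$ gives a value $a_\pf$ of the required valuation. Every element of $1+4\pf\ocal_\pf$ is a square. Finally (v) follows from the Jordan splitting, since the number of unimodular lattices of rank at most $n$ is bounded independently of $\pf$.
\end{proof}

For a finite set $\Sigma$ of primes let
\[
G_\Sigma=\bba_f^\times\Big/K^\times\prod_{\pf\in\Sigma}\ocal_\pf^{\times2}\prod_{\pf\notin\Sigma}\ocal_\pf^\times .
\]
This is a quotient of a ray class group, and its order is $O(2^{\#\Sigma})$.

\begin{lem}\label{lem;global}
Let $L\in\lcal$, and let $\Sigma$ contain its wild primes.
\begin{itemize}
\item[(i)] The number of classes in the genus of $L$ is at most the index in $G_\Sigma$ of the subgroup generated by the tame primes outside $\Sigma$.
\item[(ii)] Suppose that $0\ne a\in\ocal$ is represented by every $L_\pf$, and that $v_\pf(a\det L)$ is odd at some prime which is not wild. Then $L$ represents $a$.
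\end{itemize}
\end{lem}

\begin{proof}
The space $V=KL$ is isotropic at every archimedean place. By the theorems of Eichler and Kneser \cite[102:7, 104:5]{OM}, the spinor norm identifies the proper classes in the genus with the group $G(L)=\bba_f^\times/K^\times\prod_\pf\theta(L_\pf)$. So (i) follows from Lemma~\ref{lem;local}.

Part (ii) is due to Kneser~\cite{Kn}, and we recall the argument. By the Hasse--Minkowski theorem there is $x\in V$ with $Q(x)=a$. By Witt's theorem $x\in\sigma L$ for some $\sigma\in\mathrm{SO}(V)(\bba_f)$. Then $x\in\sigma'\sigma L$ for every $\sigma'\in\mathrm{SO}(x^\perp)(\bba_f)$, so it is enough to show that the spinor norms of these $\sigma'$ cover $G(L)$. For $n\geq4$ they give all of $\bba_f^\times$. For $n=3$ they give the norms from $E=K(\sqrt{-a\det L})$. By class field theory, a nontrivial character of $G(L)$ which is trivial on these norms must be the quadratic character of $E/K$. That character is ramified at the given prime, whereas the characters of $G(L)$ are ramified only at wild primes.
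\end{proof}

\begin{lem}\label{lem;genera}
The genera in $\lcal$ of scale $\cf$ correspond bijectively to the following data:
\begin{itemize}
\item an element $d\in K^\times/U^2$;
\item at each real place, an indefinite signature compatible with the sign of $d$;
\item at each $\pf$, a lattice of scale $\cf\ocal_\pf$ and determinant $d\,\ocal_\pf^{\times2}$;
\end{itemize}
subject to the condition that the product of the Hasse invariants is $1$.
\end{lem}

\begin{proof}
Such data come from a quadratic space $V$ of determinant $d$ and a lattice $L\subset V$, see \cite[72:1, 81:14]{OM}. Choose a basis $e_i$ of $V$ with Gram determinant exactly $d$, and write $\bigwedge^nL=\mathfrak a\,e_1\wedge\dots\wedge e_n$. The local determinants give $\mathfrak a^2=\ocal$. Hence $L$ is free and $\det L=d$. The same argument shows that all the lattices in the genus of a free lattice are free, with the same determinant modulo $U^2$.
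\end{proof}

The three lemmas together give, for every ideal $\wf\tf$ factored as above,
\begin{equation}\label{e;perideal}
\#\{L\in\lcal:\ (\det L)=\wf\tf\}\ll\tau(\wf)^C\,2^{\omega(\tf)} .
\end{equation}

We will use the following case of \cite[Theorem 01]{HT}. Let $f\geq0$ be a multiplicative function on the positive integers. Suppose that, for some $b$, we have $f(p)\leq b$ and $f(p^k)\leq(k+1)^bp^{k/3}$. Then for $Y\geq1$
\begin{equation}\label{e;HT}
\sum_{D\leq Y}f(D)\ll_b\frac{Y}{\log2Y}\exp\Big(\sum_{p\leq Y}\frac{f(p)}p\Big).
\end{equation}

\section{Producing small values}\label{sec;small}

In this section we show that $m(L)\leq R$ unless the integer $D(L)$ has one of three rare properties, see Proposition~\ref{prop;small}. Throughout, $0<\eta<1/10$ is fixed, $A=6n$, and $R$ is large in terms of $\eta$.

\medskip
\textbf{Character sums.} For $\phi\in C_c^\infty(K_\infty)$ and $Z\geq1$ put $\phi_Z(x)=\phi(Z^{-1/g}x)$. Let $c_\phi$ be the integral of $\phi$ for the Haar measure in which $\ocal$ has covolume one.

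\begin{lem}\label{lem;poisson}
Let $\psi$ be a function on $\ocal/\mf$ with mean $\bar\psi$. Suppose that its Fourier coefficients, taken with respect to the probability measure, are bounded by $H$. Then for every $B\geq1$
\[
\sum_{a\in\ocal}\psi(a)\phi_Z(a)=c_\phi\bar\psi Z+O_{\phi,B}\bigl(HZ(\Nm\mf/Z)^B\bigr).
\]
\end{lem}

\begin{proof}
By Poisson summation the error is at most $HZ\sum|\hat\phi(Z^{1/g}\xi)|$, where $\xi$ runs over the nonzero elements of the fractional ideal dual to $\mf$. These have norm $\gg1/\Nm\mf$. So the points $Z^{1/g}\xi$ and $0$ are at mutual distance at least some $s\gg(Z/\Nm\mf)^{1/g}$. As $\hat\phi$ decays rapidly, the sum is $O(s^{-gB})$.
\end{proof}

Fix a nonzero $\phi\geq0$ supported where $1/2\leq|x|_v\leq1$ for all archimedean $v$, with $|\cdot|_v$ the ordinary absolute value. The integers in the support of $\phi_R$ satisfy $0<\Nm a\leq R$, and any ideal has only $O(1)$ generators there. For squarefree ideals $\ff,\ef$ prime to $\qf$ and a residue $a_0$ modulo $\qf$, put
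\[
\chi_\ff(a)=\prod_{\pf\mid\ff}\Big(\frac a\pf\Big),\qquad T(\ff,\ef,a_0)=\sum_{a\in\ef,\ a\equiv a_0\ (\qf)}\chi_\ff(a)\phi_R(a).
\]
The sum vanishes unless $\ff$ and $\ef$ are coprime. Lemma~\ref{lem;poisson} with $B=1$ and the size of Gauss sums give
\begin{equation}\label{e;PV}
T(\ocal,\ef,a_0)=\frac{c_\phi R}{\Nm(\ef\qf)}+O(1),\qquad T(\ff,\ef,a_0)\ll(\Nm\ff)^{1/2}\quad(\ff\ne\ocal).
\end{equation}
We call $\ff$ \emph{exceptional} if $1<\Nm\ff\leq R^A$ and $|T(\ff,\ef,a_0)|>R^{1-4\eta}$ for some $\ef$ and $a_0$.

\begin{lem}\label{lem;exceptional}
Every exceptional ideal has norm $\gg R^{2-8\eta}$, and there are only $O(R^{C\eta})$ of them.
\end{lem}

\begin{proof}
The first assertion follows from \eqref{e;PV}. Trivially $T(\ff,\ef,a_0)\ll R/\Nm\ef$, so only $O(R^{4\eta})$ pairs $(\ef,a_0)$ can occur. Fix one of them and put $j=2A+1$. Then
\[
T(\ff,\ef,a_0)^j=\sum_{b\in\ocal}c(b)\chi_\ff(b),
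\]
where $c(b)\geq0$ does not depend on $\ff$ and is supported where $|b|_v\leq R^{j/g}$ for all $v$. We have $\sum_bc(b)\ll R^j$, and $c(b)\ll R^\eta$ by the divisor bound. Hence $\sum_bc(b)^2\ll R^{j+\eta}$.

Choose $\phi^*\in C_c^\infty(K_\infty)$ with $\phi^*\geq0$ and $\phi^*=1$ where all $|x|_v\leq1$. Consider the vectors $u_\ff=\chi_\ff\cdot(\phi^*_{R^j})^{1/2}\in\ell^2(\ocal)$, for $\Nm\ff\leq R^A$. There are $O(R^A)$ of them, and $\|u_\ff\|^2\ll R^j$. If $\ff\neq\ff'$, then $\chi_\ff\chi_{\ff'}$ has mean zero modulo $\ff\ff'$, and $\Nm(\ff\ff')\leq R^{j-1}$. So Lemma~\ref{lem;poisson} with $B=j$ gives $\langle u_\ff,u_{\ff'}\rangle=O(1)$. The Gram matrix of these vectors therefore has norm $O(R^j)$, and
\[
\sum_{\Nm\ff\leq R^A}|T(\ff,\ef,a_0)|^{2j}=\sum_{\Nm\ff\leq R^A}|\langle c,u_\ff\rangle|^2\ll R^{2j+\eta}.
\]
Thus the given pair accounts for $O(R^{(8j+1)\eta})$ exceptional ideals.
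\end{proof}

\textbf{Lattices with a large minimum.} For a positive integer $D$ let $D^\sharp$ be the product of the prime powers $p^k\,\|\,D$ with $k\geq2$. Let $D_R$ be the product of those with $k\geq2$ or $p\leq2R$. We call $D$ \emph{$R$-irregular} if at least one of the following holds.
\begin{itemize}
\item[(a)] $D^\sharp>R^A$.
\item[(b)] $\tau(D_R)^g>R^\eta$.
\item[(c)] $(\Nm\ff)^{n-1}$ divides $D$ for some exceptional $\ff$.
\end{itemize}

\begin{prop}\label{prop;small}
If $L\in\lcal$ and $m(L)>R$, then $D(L)$ is $R$-irregular.
\end{prop}

\begin{proof}
Suppose that $D=D(L)$ satisfies none of (a), (b), (c). Let $\yf$ be the product of the wild primes outside $\Sigma_0$ and of the tame primes of norm at most $R$. Each of these divides $D_R$, so $2^{\omega(\yf)}\leq\tau(D_R)^g\leq R^\eta$.

Let $\Pf\mid\yf$ be the product of the primes outside $\Sigma_0$ modulo which the form has rank one. For $\pf\mid\Pf$ let $\epsilon_\pf$ be the value of $\chi_\pf$ on the units represented by $L_\pf$, and put $\epsilon_\ff=\prod_{\pf\mid\ff}\epsilon_\pf$. If $\ff\mid\Pf$, then $(\Nm\ff)^{n-1}$ divides $D^\sharp$ by Lemma~\ref{lem;local}(iii). Hence $\Nm\ff\leq R^A$, and $\ff$ is not exceptional.

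Choose $a_0$ congruent to the element $a_\pf$ of Lemma~\ref{lem;local}(iv) at every $\pf\in\Sigma_0$. Consider
\begin{align*}
W&=\sum_{\substack{a\equiv a_0\ (\qf)\\ (a,\yf)=1}}\phi_R(a)\prod_{\pf\mid\Pf}\bigl(1+\epsilon_\pf\chi_\pf(a)\bigr)\\
&=\sum_{\ff\mid\Pf}\ \sum_{\ef\mid\yf}\epsilon_\ff(-1)^{\omega(\ef)}\,T(\ff,\ef,a_0).
\end{align*}
By \eqref{e;PV} the terms with $\ff=\ocal$ add up to
\[
\frac{c_\phi R}{\Nm\qf}\prod_{\pf\mid\yf}(1-q_\pf^{-1})+O(R^\eta)\gg R^{1-\eta}.
\]
There are at most $R^{2\eta}$ other terms, each of size at most $R^{1-4\eta}$. So $W\gg R^{1-\eta}$.

The integers $a\equiv a_0 \pmod\qf$ have bounded valuations in $\Sigma_0$. Hence those whose valuations outside $\Sigma_0$ are all even contribute $O(R^{1/2+\eta})$ to $W$. We can therefore choose $a$ which contributes a positive term and has odd valuation at some $\pf_1\notin\Sigma_0$.

Since $0<\Nm a\leq R$ and $(a,\yf)=1$, no prime outside $\Sigma_0$ divides both $a$ and $\det L$. In particular $\pf_1$ is good. By Lemma~\ref{lem;local} every $L_\pf$ represents $a$, and then $L$ represents $a$ by Lemma~\ref{lem;global}(ii). Thus $m(L)\leq R$.
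\end{proof}

\textbf{Irregular integers are rare.} The next lemma allows a general weight, so that it applies to both theorems.

\begin{lem}\label{lem;rare}
Fix $\vare,\beta>0$ and $z\geq0$. Let $F$ be a multiplicative function with
\[
0\leq F(p^k)\leq(k+1)^C,\qquad\sum_{p\leq Y}\frac{F(p)}p\leq\beta\log\log3Y+O(1).
\]
If $\eta$ is small enough in terms of $\vare$, then for all $Y\geq2$
\[
\sum_{\substack{D\leq Y\\ D\ R\text{-irregular}}}F(D)\tau(D_R)^z\ll R^{-2(n-1)+\vare}\,Y(\log Y)^{\beta-1}.
\]
\end{lem}

\begin{proof}
Put $f(D)=F(D)\tau(D_R)^z$. For any fixed $z'\geq0$ we may apply \eqref{e;HT} to the multiplicative function $f(D)\tau(D_R)^{z'}(D^\sharp)^{1/3}$. This gives
\begin{equation}\label{e;rankin}
\sum_{D\leq Y}f(D)\tau(D_R)^{z'}(D^\sharp)^{1/3}\ll(\log R)^{O(1)}\,Y(\log2Y)^{\beta-1}\qquad(Y\geq1).
\end{equation}
Take $z'=2ng/\eta$. In case (a) and in case (b) the extra factor $\tau(D_R)^{z'}(D^\sharp)^{1/3}$ exceeds $R^{2n}$. So these two cases contribute an acceptable amount.

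For case (c) fix $e=\Nm\ff$. Write $D=D_1D_2$, where $D_1$ is composed of primes dividing $e$ and $(D_2,e)=1$. Then $e^{n-1}\mid D_1$. Apply \eqref{e;rankin} to the sum over $D_2$, and use $\log2Y\ll\log(2Y/D_1)\log2D_1$ when $\beta<1$. Thus this $e$ contributes at most a constant times
\begin{multline*}
(\log R)^{O(1)}\,Y(\log Y)^{\beta-1}\sum_{D_1}\frac{f(D_1)\log2D_1}{D_1}\\
\ll(\log R)^{O(1)}\,e^{-(n-1)+\eta}\,Y(\log Y)^{\beta-1}.
\end{multline*}
By Lemma~\ref{lem;exceptional}, the sum of $e^{-(n-1)+\eta}$ over the exceptional ideals is $O(R^{-2(n-1)+C\eta})$.
\end{proof}

\begin{cor}\label{cor;tail}
For every $\vare>0$ and all $R\geq1$, $Y\geq2$,
\[
\#\{L\in\lcal:\ D(L)\leq Y,\ m(L)>R\}\ll_\vare R^{-2(n-1)+\vare}\,Y\log Y .
\]
\end{cor}

\begin{proof}
Let $F(D)$ be the sum of the right side of \eqref{e;perideal} over the ideals of norm $D$. This is multiplicative. For almost all $p$, the value $F(p)$ is twice the number of ideals of norm $p$. So Lemma~\ref{lem;rare} applies with $\beta=2$ and $z=0$, and for large $R$ the claim follows from Proposition~\ref{prop;small}. For bounded $R$ it follows from \eqref{e;HT}.
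\end{proof}

One cannot expect to obtain arbitrarily large powers of $R$ here by simple means. Let $K=\bbq$, let $p\equiv1\pmod4$, and let $n_p$ be the least non-residue modulo $p$. The form $n_px_1^2-p(x_2^2+\dots+x_n^2)$ has minimum $n_p$. So such a bound would imply Vinogradov's conjecture $n_p\ll p^\vare$.

\section{Proof of Theorem~\ref{thm;classes}}\label{sec;proof}

We first show that the localizations of a lattice of large determinant behave independently. We then use Corollary~\ref{cor;tail} to integrate $m^n$.

\medskip
\textbf{The local model.} For $\cf\in\ccal$ let $\Omega_\pf(\cf)$ be the countable set of classes of $\ocal_\pf$-lattices of scale $\cf\ocal_\pf$. Give the class $\Lambda_\pf$ the mass
\[
\lambda_\pf(\Lambda_\pf)=\frac{(1-q_\pf^{-1})^2}{[\ocal_\pf^\times:\ocal_\pf^{\times2}]\;q_\pf^{\,v_\pf(\det\Lambda_\pf)}} .
\]
Let $\pf\notin\Sigma_0$. By Lemma~\ref{lem;local} the good, tame and wild classes have total masses
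\[
(1-q_\pf^{-1})^2,\qquad2q_\pf^{-1}(1-q_\pf^{-1})^2,\qquad O(q_\pf^{-2})
\]
respectively. These add up to $1+O(q_\pf^{-2})$. So the $\lambda_\pf$ define a finite measure $\lambda$ on
\[
\Omega=\bigsqcup_{\cf\in\ccal}\ \prod_\pf\Omega_\pf(\cf).
\]
Almost every $\Lambda\in\Omega$ has finitely many wild primes, and therefore has a wild part $\wf(\Lambda)$. Let $m^*(\Lambda)\leq\infty$ be the least norm of a nonzero $a\in\ocal$ which is represented by every $\Lambda_\pf$. Each $L\in\lcal$ defines a point of $\Omega$, which we also denote by $L$.

A \emph{cylinder} is a subset of $\Omega$ obtained as follows. We fix $\cf$, fix the components in a finite set $\Sigma\supset\Sigma_0$, and require that no prime outside $\Sigma$ be wild. We call a subset of $\lcal$ \emph{negligible} if it has $o(Y\log Y)$ elements with $D(L)\leq Y$.

Let $\chi$ be a ray class character whose modulus is supported in $\Sigma$, and let $\tf$ run over the squarefree ideals prime to $\Sigma$. The series $\sum2^{\omega(\tf)}\chi(\tf)\Nm\tf^{-s}$ is $L(s,\chi)^2$ times a series which converges absolutely for $\Re s>1/2$. Therefore
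\begin{equation}\label{e;squarefree}
\sum_{\Nm\tf\leq Y}2^{\omega(\tf)}\chi(\tf)=\bigl(\mathbf 1_{\chi=1}\,\rho^2P_\Sigma+o(1)\bigr)Y\log Y,
\end{equation}
where
\[
P_\Sigma=\prod_{\pf\in\Sigma}(1-q_\pf^{-1})^2\prod_{\pf\notin\Sigma}(1-q_\pf^{-1})^2(1+2q_\pf^{-1}).
\]

\begin{lem}\label{lem;negligible}
\begin{itemize}
\item[(i)] The number of $L\in\lcal$ with $D(L)\leq Y$ and $\Nm\wf(L)>T$ is $O(T^{-1/3}Y\log Y)$.
\item[(ii)] Let $\Pi$ be a set of primes with $\sum_{\pf\in\Pi}q_\pf^{-1}=\infty$. Then the lattices with no tame prime in $\Pi$ are negligible.
\end{itemize}
\end{lem}

\begin{proof}
Outside $\Sigma_0$ every exponent in $\wf$ is at least two, so $\sum_\wf\tau(\wf)^C\Nm\wf^{-2/3}$ converges. With \eqref{e;perideal} and \eqref{e;squarefree} this gives (i).

For (ii) take a finite $\Pi'\subset\Pi$. The same estimates and dominated convergence show that the upper limit of the count, divided by $Y\log Y$, is $O(P_{\Pi'})$. Now $P_{\Pi'}=P_\emptyset\prod_{\pf\in\Pi'}(1+2q_\pf^{-1})^{-1}$, which tends to $0$ as $\Pi'$ increases.
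\end{proof}

\begin{prop}\label{prop;cylinder}
For every cylinder $E$ we have
\[
\#\{L\in E:\ D(L)\leq Y\}\sim\kappa\,\lambda(E)\,Y\log Y,\qquad\kappa=\frac{[U:U^2]\,(n-1)^{r_1}\rho^2}{2^{r_1+1}h}.
\]
\end{prop}

\begin{proof}
Let $E$ be given by $\cf$, $\Sigma$ and $(\Lambda_\pf)_{\pf\in\Sigma}$, and put $\df=\prod_{\pf\in\Sigma}\pf^{v_\pf(\det\Lambda_\pf)}$. Fix one of the $(n-1)^{r_1}$ choices of signatures. We first count genera, using Lemma~\ref{lem;genera}.

The elements of $K^\times$ which are units at $\Sigma$ map onto
\[
\Phi=\{\pm1\}^{r_1}\times\prod_{\pf\in\Sigma}\ocal_\pf^\times/\ocal_\pf^{\times2}.
\]
Let $K_1$ be the kernel, and let $\bar U$ be the image of $U$. Let $\gcal$ be the group of fractional ideals prime to $\Sigma$, modulo those generated by elements of $K_1$. Then
\[
\#\gcal=h\,\#\Phi/\#\bar U,\qquad[U\cap K_1:U^2]=[U:U^2]/\#\bar U .
\]
By weak approximation, the determinants $d$ with the prescribed signs and the prescribed classes at $\Sigma$ form one coset of $K_1$. Write $(d)=\df\tf'$. Then $\tf'$ runs over the squarefree ideals in one class of $\gcal$, and each such ideal arises from $[U\cap K_1:U^2]$ values of $d$ modulo $U^2$.

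If $\tf'\neq\ocal$, then Lemma~\ref{lem;local}(i), (ii) and the condition on the Hasse invariants leave exactly $2^{\omega(\tf')-1}$ genera for each $d$. By \eqref{e;squarefree}, the number of genera with $D\leq Y$ is asymptotic to
\[
\frac{[U:U^2]}{2h\,\#\Phi}\cdot\frac{\rho^2P_\Sigma}{\Nm\df}\,Y\log Y=\frac{[U:U^2]\rho^2}{2^{r_1+1}h}\,\lambda(E)\,Y\log Y .
\]

It remains to pass from genera to classes. Each class of $G_\Sigma$ contains a set of primes of positive density. By Lemma~\ref{lem;negligible}(ii), outside a negligible set $L$ has a tame prime, not in $\Sigma$, in every class of $G_\Sigma$. Its genus is then a single class, by Lemma~\ref{lem;global}(i).
\end{proof}

Call $E\subset\Omega$ \emph{admissible} if $E\cap\{\Nm\wf\leq T\}$ is a finite union of cylinders for every $T$. Such a union can be written as a disjoint one by enlarging $\Sigma$. Letting $T\to\infty$, Proposition~\ref{prop;cylinder} and Lemma~\ref{lem;negligible}(i) give, for admissible $E$,
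\begin{equation}\label{e;admissible}
\#\{L\in E:\ D(L)\leq Y\}=\bigl(\kappa\lambda(E)+o(1)\bigr)Y\log Y .
\end{equation}

\textbf{Proof of Theorem~\ref{thm;classes}.} Fix $R$. A good prime, or a tame prime of norm greater than $R$, imposes no condition on the local representation of integers of norm at most $R$. Hence the sets $\{m^*=k\}$ and $\{m^*>R\}$ are admissible. Moreover, by Lemma~\ref{lem;global}(ii),
\begin{equation}\label{e;localmin}
\begin{gathered}
\text{if $L$ has a tame prime of norm greater than $R$,}\\
\text{then for each $k\leq R$ we have }\ m(L)=k\iff m^*(L)=k .
\end{gathered}
\end{equation}
The lattices with no such prime are negligible. So \eqref{e;admissible} and Corollary~\ref{cor;tail} give $\lambda(m^*>R)\ll R^{-2(n-1)+\vare}$. Since $2(n-1)>n$, the integral in \eqref{e;gamma} is finite. It is positive because $m^*\geq1$.

A unit $u\notin U^2$ is a nonsquare at a set of primes of positive density. By Lemma~\ref{lem;local}(ii) and Lemma~\ref{lem;negligible}(ii), the lattices fixed by $u$ are negligible. Thus $U/U^2$ acts freely outside a negligible set. For each fixed $k$, the number of orbits with $m(L)=k$ and $D(L)\leq k^nX$ is therefore
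\[
\Big(\frac{\kappa}{[U:U^2]}\,k^n\lambda(m^*=k)+o(1)\Big)X\log X .
\]

By \eqref{e;reduction}, $\ncal_n(X)$ is the sum of these numbers over all $k$. We group the terms with $k>R_0$ into ranges $R<k\leq2R$ with $R=2^iR_0$. Corollary~\ref{cor;tail} with $\vare=1/4$ bounds their total by a constant times
\[
\sum_{R}R^{-2(n-1)+1/4}\,(2R)^nX\log\bigl((2R)^nX\bigr)\ll R_0^{-1/2}X\log X ,
\]
uniformly for $X\geq2$. Letting first $X$ and then $R_0$ tend to infinity proves the first assertion.

A lattice in $\lcal$ is anisotropic if and only if some $L_\pf$ is anisotropic. For $n=4$ this can happen only at a wild prime. So the condition is admissible, and the same proof applies. The condition holds on a cylinder, so the constant is positive.

For $n=3$, each large $\pf$ is tame and anisotropic with probability $\gg1/q_\pf$, by Lemma~\ref{lem;local}(ii). Hence almost every $\Lambda$ has an anisotropic component. The condition of being anisotropic at some prime in a fixed finite set is admissible. Letting that set increase gives $\liminf\ncal_3^\an(X)/(X\log X)\geq\gamma_3$, and of course $\ncal_3^\an\leq\ncal_3$. \qed

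\section{The points of the spectrum}\label{sec;points}

We now prove Theorem~\ref{thm;points}. Write $\delta=\delta_K$ and $\ell(X)=X(\log X)^{\delta-1}$. Let $F_0$ be the indicator function of the norms of ideals. It is multiplicative, and by Chebotarev's theorem it satisfies the hypotheses of Lemma~\ref{lem;rare} with $\beta=\delta$.

We need the following form of the Selberg--Delange theorem, see \cite{Se} and \cite{LM}. Let $f$ be multiplicative with $|f|\leq1$. Suppose that, for almost all $p$, the value $f(p)$ is a class function of the Frobenius element of $p$ in a fixed Galois extension of $\bbq$. Let $\beta$ be the mean of this class function. Then
\begin{equation}\label{e;SD}
\sum_{t\leq Y}f(t)=c_fY(\log Y)^{\beta-1}+O\bigl(Y(\log Y)^{\Re\beta-2}\bigr),
\end{equation}
and $c_f>0$ if $f\geq0$ and $\beta>0$.

\begin{lem}\label{lem;fewminima}
Let $R$ be large. Among the lattices $L\in\lcal$ with $D(L)=D$, the minimum takes only $O(\tau(D_R)^C)$ values not exceeding $2R$.
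\end{lem}

\begin{proof}
If $D=D_R$, this follows from \eqref{e;perideal}. Otherwise some prime $p>2R$ divides $D$ exactly once, so $L$ has a tame prime of norm $p$. By \eqref{e;localmin} we may replace $m$ by $m^*$. The integers of norm at most $2R$ which are represented everywhere locally are determined by the $L_\pf$ for two kinds of primes: those in $\Sigma_0$, and those which divide both $\det L$ and $D_R$. There are at most $\tau(D_R)^g$ ideals of norm $D_R$. By Lemma~\ref{lem;local}(v), each allows $O(\tau(D_R)^C)$ choices of these components.
\end{proof}

The next lemma is a variant of Odoni's count of the norms of algebraic integers~\cite{Od}, and we follow his idea. Let $S$ be a finite set of rational primes containing those which ramify in $K$. Let $\Sigma$ be the set of primes of $K$ above $S$, and let $\gcal$ be a quotient of a ray class group whose modulus is supported in $\Sigma$.

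\begin{lem}\label{lem;norms}
Let $\mathcal B\subset\gcal$. The number of $t\leq Y$ which are norms of squarefree ideals, prime to $\Sigma$ and with class in $\mathcal B$, is $(c+o(1))\ell(Y)$ for some $c\geq0$.
\end{lem}

\begin{proof}
For $t$ prime to $S$, let $\mathcal B(t)$ be the set of classes of the squarefree ideals of norm $t$. For coprime $t,t'$ we have $\mathcal B(tt')=\mathcal B(t)\mathcal B(t')$. For a prime $p\notin S$, the set $\mathcal B(p)$ depends only on the Frobenius class of $p$ in the Galois closure over $\bbq$ of the class field of $\gcal$. It is nonempty for a set of primes of density $\delta$. Let $H$ be the subgroup generated by all quotients of two elements of the same $\mathcal B(p)$. Each nonempty $\mathcal B(p)$ then defines an element $\psi(p)\in\gcal/H$.

By \eqref{e;HT}, the norms $t\leq Y$ with $t^\sharp>T$ number $O(T^{-1/3}\ell(Y))$. So it suffices to treat $t=t_0t_1$ with $t_0=t^\sharp$ fixed. Here $t_1$ is a squarefree norm prime to $t_0$ and to $S$.

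Consider a Frobenius class for which $\mathcal B(p)\neq\emptyset$, and let $\omega'(t_1)$ be the number of prime factors of $t_1$ in it. Applying \eqref{e;HT} to $F_0\,2^{-\omega'}$ shows that only $o(\ell(Y))$ values $t_1\leq Y$ have $\omega'(t_1)<\#\gcal$. We discard these, for every such class. If a subset of $\gcal$ contains $1$, then its $i$-fold product is the subgroup it generates, for all $i\geq\#\gcal$. So for the remaining $t_1$, the set $\mathcal B(t_1)$ is the whole coset $\psi(t_1)=\prod_{p\mid t_1}\psi(p)$ of $H$.

Whether $\mathcal B(t)$ meets $\mathcal B$ now depends only on $\psi(t_1)$. We detect $\psi(t_1)$ with the characters $\chi$ of $\gcal/H$ and apply \eqref{e;SD} to $\chi\circ\psi$, extended by zero. The corresponding mean $\beta$ has $|\beta|\leq\delta$. So either $\beta=\delta$ or $\Re\beta<\delta$, and in both cases the sum is a constant times $\ell(Y)$, up to $o(\ell(Y))$.
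\end{proof}

\textbf{Proof of Theorem~\ref{thm;points}.} By \eqref{e;reduction} we must count the distinct numbers $D(L)/m(L)^n\leq X$. We first truncate.

Let $R_0$ be large, and let $R=2^iR_0$ with $i\geq0$. By Proposition~\ref{prop;small}, Lemma~\ref{lem;fewminima} and Lemma~\ref{lem;rare}, the number of pairs $(m(L),D(L))$ with $R<m(L)\leq2R$ and $D(L)\leq(2R)^nX$ is
\[
\ll\sum_{\substack{D\leq(2R)^nX\\ D\ R\text{-irregular}}}F_0(D)\tau(D_R)^C\ll R^{2-n+1/2}\,\ell(X).
\]
So the lattices with $m(L)>R_0$ give $O(R_0^{-1/2}\ell(X))$ points. If $\Nm\wf(L)>T$, then $D(L)^\sharp\gg T$. By \eqref{e;HT}, the lattices with $m(L)\leq R_0$ and $\Nm\wf(L)>T$ give $O(R_0^{n+1}T^{-1/3}\ell(X))$ points.

To prove that the count divided by $\ell(X)$ has a finite limit, it is therefore enough to do so for the lattices with $m(L)\leq R_0$ and $\Nm\wf(L)\leq T$, where $R_0$ and $T$ are fixed.

Let $S$ be the set of primes up to some bound exceeding $R_0$ and $T$. Take the bound so large that $S$ contains the ramified primes and that the set $\Sigma$ of primes above $S$ contains $\Sigma_0$. Write $(\det L)=\df\tf'$ as in the proof of Proposition~\ref{prop;cylinder}. Then
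\[
D(L)/m(L)^n=xt,\qquad x=\Nm\df/m(L)^n,\qquad t=\Nm\tf' .
\]
Here $x$ lies in a finite set of $S$-units and $t$ is prime to $S$. So the product $xt$ determines both $x$ and $t$.

Suppose that $t>1$. By \eqref{e;localmin}, the number $x$ depends only on the cylinder over $\Sigma$ which contains $L$. By the proof of Proposition~\ref{prop;cylinder}, a given cylinder and given signatures occur together with a squarefree $\tf'\ne\ocal$ exactly when $\tf'$ lies in one specified class of the group $\gcal$ defined there. Hence for each $x$ there is $\mathcal B_x\subset\gcal$ with the following property: $xt$ occurs if and only if $t$ is the norm of a squarefree ideal with class in $\mathcal B_x$. Lemma~\ref{lem;norms} now gives the limit.

For $M_4^\an$ we keep only the cylinders with an anisotropic component. For $M_3^\an$ note that, if $\tf'$ has two prime factors, we may choose the lattice to be anisotropic at one of them and adjust the product of the Hasse invariants at the other. Only $O(X/\log X)=o(\ell(X))$ values of $t$ come from a prime ideal $\tf'$. So the limit is the same as for $M_3$.

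It remains to show that the limits are positive. Fix an odd prime $\pf$, a totally positive $a\in\ocal$ which is a nonsquare unit at $\pf$, and $\pi\in\ocal$ with $v_\pf(\pi)=1$. For $y\in\ocal$ with $y\equiv1\pmod\pf$ consider the diagonal forms
\[
\langle1,-a,\pi y\rangle\quad(n=3),\qquad\langle1,-a,\pi,-a\pi y,1,\dots,1\rangle\quad(n\geq4).
\]
They are indefinite and have minimum $1$, so their Markov invariant is a constant divided by $\Nm y$. For $n\leq4$ they are anisotropic at $\pf$.

By \eqref{e;SD}, the ideals prime to $\pf$ have $\gg\ell(Y)$ distinct norms up to $Y$. A fixed proportion of these norms come from a single ray class modulo $\pf$. Multiplying by a fixed integral ideal in the inverse class, we see that $\Nm y$ takes $\gg\ell(Y)$ values up to $Y$. \qed

\end{document}
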